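\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,hyperref}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\opt}{\mathrm{opt}}
\newcommand{\len}{\mathrm{len}}
\newcommand{\ex}{\mathrm{ex}}
\newcommand{\ch}{\mathrm{ch}}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}[theorem]{Problem}

\title{Euclidean Noncrossing Steiner Spanners of\\ Instance-Optimal Length}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Given $n$ points in the plane and $\eps>0$, we seek a shortest network, with Steiner points allowed, in which the route between any two of the points is at most $1+\eps$ times their distance. We give a polynomial-time algorithm whose output is within an absolute constant factor of the optimum on every instance, with no relaxation of the stretch. The best previous ratio that we know of is $O(1/\eps)$. Our network is noncrossing and has $O(n/\eps^{3/2})$ Steiner points, which is nearly optimal in the worst case. In $\R^d$ we obtain the ratio $(\log\frac1\eps)^{O(d)}$. As an application, we show that the stretch--length exponent of Aldous and Lando exists and equals $3/4$. The analysis rests on Jones's traveling salesman theorem from geometric measure theory.
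\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}\label{sec:intro}

A spanner replaces the complete graph on a point set by a cheaper network with almost the same distances~\cite{NS07}. For a finite set $P\subset\R^d$, a \emph{Steiner $(1+\eps)$-spanner} is a finite straight-line graph whose vertex set contains $P$ and in which any two points $a,b\in P$ are joined by a path of length at most $(1+\eps)|ab|$. The vertices outside $P$ are \emph{Steiner points}. In the plane, the spanner is \emph{noncrossing} if its edges meet only at common endpoints. This is a basic model of a road network, and its main cost is the total edge length $\len(G)$.

In the plane, the worst case is by now well understood. Bhore and T\'oth~\cite{BT22} showed that length $O(1/\eps)$ times that of a minimum spanning tree (MST) suffices, matching a lower bound of Le and Solomon~\cite{LS25}. Bhore, Kisfaludi-Bak, Milenkovi\'c, T\'oth, W\k{e}grzycki and Wong~\cite{BKM26} showed that $O(n/\eps^{3/2})$ Steiner points suffice for a noncrossing spanner, and that the exponent cannot be lowered. They asked whether this size is compatible with near-optimal length.

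A worst-case bound says little about a given input. Let $\opt_\eps(P)$ be the infimum of $\len(G)$ over all Steiner $(1+\eps)$-spanners $G$ for $P$. In the plane, its ratio to the MST ranges from a constant to $\Theta(1/\eps)$, so a construction that is optimal in the worst case may be far too long for the points at hand. We therefore study the question of length in its strongest form.

\begin{problem}\label{prob}
Given $P$ and $\eps$, compute a sparse noncrossing Steiner $(1+\eps)$-spanner for $P$ whose length is close to $\opt_\eps(P)$.
\end{problem}

\paragraph{Previous work.}
Every connected Steiner network has at least half the length of the MST. Worst-case bounds thus give the approximation ratio $O(1/\eps)$ in the plane~\cite{BT22} and $\widetilde O(\eps^{-(d+1)/2})$ in $\R^d$~\cite{LS23}. We know of no ratio for Steiner spanners that is subpolynomial in $1/\eps$.

Without Steiner points, the problem is NP-hard~\cite{CC13}, and its instance-optimal version was studied by Le, Solomon, Than, T\'oth and Zhang~\cite{LSTTZ24}. They showed that the classical greedy spanner can be $\Omega(1/\eps)$ times longer than necessary. They also gave a \emph{bicriteria} algorithm: its output has stretch $1+\eps\cdot2^{O(\log^*(d/\eps))}$ and is within a constant factor of the shortest non-Steiner $(1+\eps)$-spanner. Their benchmark can be polynomially larger than $\opt_\eps(P)$.

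\subsection{Contributions and technical highlights}

\paragraph{The plane.}
Our main result solves Problem~\ref{prob} up to a constant factor.

\begin{theorem}\label{thm:main}
There is an absolute constant $C$ with the following property. For every set $P$ of $n$ points in the plane and every $\eps\in(0,1]$, one can compute a noncrossing Steiner $(1+\eps)$-spanner with $O(n/\eps^{3/2})$ Steiner points and length at most $C\cdot\opt_\eps(P)$.
\end{theorem}

All our algorithms run in time polynomial in $n$ and $1/\eps$ on a real RAM. The competitor in Theorem~\ref{thm:main} has the same stretch as our spanner and may use any number of Steiner points. If crossings are permitted, our spanner needs only $O(n/\sqrt\eps)$ edges, which is optimal in the worst case~\cite{LS25,BT22}. The constant $C$ is large, and we have not tried to optimize it.

The proof also shows that the optimum is stable under changes of $\eps$.

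\begin{corollary}\label{cor:stable}
For every finite $P\subset\R^2$ and every $\eps\in(0,1]$, we have $\opt_{\eps/4}(P)=O(\opt_\eps(P))$.
\end{corollary}

This is false without Steiner points. Take two opposite sides of a $1\times\frac1{10}\sqrt\eps$ rectangle, at distance $1$, and put points on them at spacing $2\eps$. Add one point on their bisector, at distance $\sqrt\eps$ from the center. A star at this point, together with the two sides, has stretch $1+4\eps$ and length $O(1/\sqrt\eps)$. Stretch $1+\eps$ requires all $\Omega(1/\eps)$ edges between the two sides.

\paragraph{Higher dimensions.}
For $d\ge3$ we lose a polylogarithmic factor, which does not depend on $n$.

\begin{theorem}\label{thm:high}
Fix $d\ge3$. For every finite $P\subset\R^d$ and every $\eps\in(0,1]$, one can compute a Steiner $(1+\eps)$-spanner of length $O\big((\log\frac2\eps)^{O(d)}\cdot\opt_\eps(P)\big)$.
\end{theorem}

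\paragraph{Points in a square.}
Aldous and Lando~\cite{AL15} studied the length per unit area that is needed for stretch $1+\eps$, for random and for worst-case points of average density one. They proved bounds of order $\eps^{-3/8}$ from below and $\eps^{-5/4}$ from above, and asked whether there is a scaling exponent. After rescaling to a square of area $n$, the next theorem shows that it is $3/4$ in both cases.

\begin{theorem}\label{thm:square}
Let $\eps>0$ be sufficiently small. Every set $P$ of $n$ points in $[0,1]^2$ has $\opt_\eps(P)=O(\eps^{-3/4}\sqrt n)$. If $n\sqrt\eps$ exceeds a sufficiently large constant and the points are independent and uniform, then $\mathbb E\,\opt_\eps(P)=\Omega(\eps^{-3/4}\sqrt n)$.
\end{theorem}

\paragraph{Techniques.}
The algorithm is the greedy spanner of Alth\"ofer et al.~\cite{ADDJS93} with one change. Whenever it adds an edge $ab$, it also adds a \emph{funnel} at each end, which lets all similar pairs share that edge. In the plane, a funnel has length $O(|ab|)$. Our funnels are a variant of Solomon's shallow-light trees~\cite{Sol15}, which were used for Steiner spanners in~\cite{LS25,BT22}.

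The main task is to compare the greedy edges with an unknown competitor $G$. As in the lower bounds of~\cite{LS25,BT22}, each greedy edge forces $G$ to have a comparable length of edges that are close to it in position and direction. The obstacle is that one part of $G$ may serve greedy edges of arbitrarily many scales. Charging each scale separately would lose a factor that grows with $n$.

We fix a direction and stretch space by about $1/\sqrt\eps$ in the orthogonal directions, much as in~\cite{BKM26}. From the paths of $G$ we select a few \emph{trunks}, whose total length can be charged to $G$, such that both ends of every greedy edge lie near trunks. Jones's theorem~\cite{Jones90,Oki92} says that the trunks look like a single line at most locations and scales. So almost every greedy edge runs along one trunk. Now suppose that such an edge has many shorter greedy edges along it. These offer a good route unless the trunk bends, so the greedy rule forces the trunk to bend between the two scales. A trunk is an almost shortest path, and so it can bend only a little in total.

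\paragraph{Organization.}
Section~\ref{sec:pre} collects the tools. Section~\ref{sec:greedy} describes the algorithm, and Section~\ref{sec:lower} compares it with the optimum. Theorems~\ref{thm:high} and~\ref{thm:square} are proved in Sections~\ref{sec:high} and~\ref{sec:square}.

\subsection{Further related previous work}

\paragraph{Light spanners.}
The greedy spanner has length $O_{d,\eps}(1)$ times the MST~\cite{DNS95,NS07}. The classical proof uses the \emph{leapfrog property}~\cite{DHN93}, and Lemma~\ref{lem:greedy}(ii) is a form of it. Without Steiner points, the worst-case length for $n$ points in the unit square is $\Theta(\eps^{-3/2}\sqrt n)$~\cite{Toth24}.

\paragraph{Shallow-light trees.}
These preserve distances from a single root. Solomon's worst-case bound for Steiner trees was recently extended to all dimensions~\cite{FKT26}. For approximating the optimum in the plane, bicriteria algorithms with polylogarithmic losses are known~\cite{LSTTZ25}.

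\paragraph{Noncrossing spanners.}
The first noncrossing Steiner $(1+\eps)$-spanners of linear size are due to Arikati et al.~\cite{Ari96}. Luu and T\'oth~\cite{LT26} bound the number of crossings when Steiner points are not allowed.

\paragraph{Geometric measure theory.}
Jones~\cite{Jones90} characterized the subsets of rectifiable curves in the plane by their flatness at all scales, and Okikiolu~\cite{Oki92} extended this to $\R^d$. Our selection of trunks is in the spirit of the stopping-time decompositions of David and Semmes~\cite{DS93}.

\section{Preliminaries}\label{sec:pre}

The dimension $d\ge2$ is fixed, and hidden constants depend only on $d$. Unless stated otherwise, $\eps$ is at most a small constant $\eps_0=\eps_0(d)$. We write $|\cdot|$ for Euclidean length and $d_G$ for distance in a graph $G$.

\paragraph{Frames.}
A \emph{frame} $(u,\sigma)$ consists of a unit vector $u$ and a number $\sigma\in(0,1]$. It gives a vector $v$ the coordinates $x=\langle v,u\rangle$ and $y=(v-xu)/\sigma\in u^\perp$. Thus $|v|=\sqrt{x^2+\sigma^2|y|^2}$. The \emph{stretched norm} is $\|v\|=\sqrt{x^2+|y|^2}$, and we also speak of stretched lengths, distances and balls. The \emph{excess} $\ex(v)=|v|-x$ is subadditive. For $x\ge0$ it satisfies
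\begin{equation}\label{eq:ex}
\ex(v)\le\min\left\{\frac{\sigma^2|y|^2}{2x},\ \sigma|y|\right\}.
\end{equation}
The excess of a polygonal path is the sum of the excesses of its segments.

\paragraph{Tracks.}
A \emph{track} in a frame is a polygonal path from a point $a$ to a point $b$ that has \emph{span} $L=x(b)-x(a)>0$ and length at most $(1+\sigma^2)L$. Its \emph{axis} is the line $ab$. The axis is the graph of an affine function $y=h(x)$, whose slope has norm at most $2$. A track is \emph{monotone} if $x$ never decreases along it. A segment of a monotone track is \emph{$\kappa$-steep} if $|\Delta y|\ge\kappa\,\Delta x$.

\begin{lemma}\label{lem:track}
For every track $\gamma$ of span $L$, there is a monotone track $\hat\gamma$ with the same endpoints whose segments with $\Delta x>0$ are contained in $\gamma$. For $1\le\kappa\le1/\sigma$, the $\kappa$-steep segments of $\hat\gamma$ satisfy $\sum|\Delta y|\le3L/\kappa$. The stretched length of $\hat\gamma$ is at most $8L$.
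\end{lemma}
\begin{proof}
Follow $\gamma$ while $x$ attains new maxima. Replace each excursion that leaves the current maximum and returns to it by a straight segment. Once $x=x(b)$, go straight to $b$. This does not increase the length. A $\kappa$-steep segment $v$ has
\[
\ex(v)=\frac{\sigma^2|\Delta y|^2}{|v|+\Delta x}\ge\frac{\sigma^2|\Delta y|}{2/\kappa+\sigma}\ge\frac{\kappa\sigma^2|\Delta y|}{3},
\]
and the total excess is at most $\sigma^2L$. For the last claim take $\kappa=1$. The steep segments have stretched length at most $6L$, and the others at most $2L$.
\end{proof}

\begin{lemma}\label{lem:four}
Let $p_0,\dots,p_3$ be points with $x(p_i)-x(p_{i-1})\ge L/11$ and $|y(p_i)-h(x(p_i))|\le\delta L$ for an affine function $h$. Then $\sum_{i=1}^3|p_{i-1}p_i|\le|p_0p_3|+66\delta^2\sigma^2L$.
\end{lemma}
\begin{proof}
Let $t_i$ and $s_i$ be the $x$-extent and the slope of $p_{i-1}p_i$. Let $\bar s$ be the slope of $p_0p_3$, which is the weighted mean of the $s_i$, and let $s$ be the slope of $h$. The Hessian of $f(z)=\sqrt{1+\sigma^2|z|^2}$ has norm at most $\sigma^2$. Hence
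\[
\sum t_if(s_i)\le|p_0p_3|+\frac{\sigma^2}2\sum t_i|s_i-\bar s|^2\le|p_0p_3|+\frac{\sigma^2}2\sum t_i|s_i-s|^2 .
\]
Each term of the last sum is at most $(2\delta L)^2/t_i\le44\delta^2L$.
\end{proof}

\paragraph{The traveling salesman theorem.}
For a cube $Q$ of side $s(Q)$, let $3Q$ be the concentric cube of side $3s(Q)$. For $\Gamma\subset\R^d$, let $\beta_\Gamma(Q)$ be the infimum of the numbers $\beta\geq0$ such that $\Gamma\cap3Q$ lies within distance $\beta\, s(Q)$ of some line.

\begin{theorem}[Jones~\cite{Jones90}, Okikiolu~\cite{Oki92}]\label{thm:jones}
If $\Gamma\subset\R^d$ is a connected union of finitely many segments, then $\sum_Q\beta_\Gamma(Q)^2s(Q)=O(\len(\Gamma))$, where the sum is over all dyadic cubes.
\end{theorem}

\paragraph{Directional meshes.}
The following construction is used only to bound the number of Steiner points after crossings are removed.

\begin{theorem}[Bhore et al.~{\cite[Section~3]{BKM26}}]\label{thm:mesh}
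The directions in the plane can be split into $k=O(1/\sqrt\eps)$ classes so that the following holds. For each class $i$ and each finite set $V\subset\R^2$, one can compute a noncrossing graph $G_i(V)$ with $O(|V|)$ edges such that
\begin{enumerate}
\item[(a)] any $a,b\in V$ whose direction is in class $i$ are joined by a path of length at most $(1+\eps)|ab|$;
\item[(b)] every segment $s$ meets $O(k)$ edges of $G_i(V)$ that are at least as long as $s$.\footnote{In~\cite{BKM26}, part (b) is stated when $s$ is an edge of another graph $G_j(V)$. Its proof is an area argument in a disk around $s$ and applies to any segment.}
\end{enumerate}
\end{theorem}

\section{A greedy Steiner spanner}\label{sec:greedy}

\paragraph{Construction.}
Let $\zeta>0$ be a small absolute constant, fixed in Lemma~\ref{lem:funnel}. Consider an ordered pair $(a,b)$ of points of $P$, with distance $\ell$ and midpoint $m$. Its \emph{own frame} is $((b-a)/\ell,\sqrt\eps)$, with the origin at $a$. Its \emph{zone} $Z(a,b)$ is the set of points with $|x|\le\zeta\ell$ and $|y|\le\zeta\ell$ in this frame.

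\begin{definition}
A \emph{funnel} for $(a,b)$ is a straight-line graph with the following property. For every $p\in P\cap Z(a,b)$ there is a point $q\in P$ with $|pq|\le\ell/8$ and a path $\gamma$ from $q$ to $m$ in the graph, such that the segment $pq$ followed by $\gamma$ has excess at most $\eps\ell/8$.
\end{definition}

The segment $pq$ need not belong to the funnel. It will be simulated by the part of the spanner that has already been built.

Start with the graph $N$ that has vertex set $P$ and no edges. Examine the pairs $\{a,b\}$ in order of nondecreasing distance. If $d_N(a,b)>(1+\eps)|ab|$, call $ab$ a \emph{greedy edge}, and add to $N$ the segments $am$ and $mb$ and funnels for $(a,b)$ and $(b,a)$. The final graph $N$ is a Steiner $(1+\eps)$-spanner.

\paragraph{Properties of the greedy edges.}
A family of segments or tracks is \emph{$\mu$-sparse} in a frame if, for every $L>0$, every stretched ball of radius $L$ contains the starting points of at most $\mu$ members with span in $[L,2L]$. The next lemma holds for any choice of funnels.

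\begin{lemma}\label{lem:greedy}
\begin{enumerate}
\item[(i)] For every unit vector $u$, the oriented greedy edges that make an angle of at most $\sqrt\eps$ with $u$ are $O(1)$-sparse in the frame $(u,3\sqrt\eps)$.
\item[(ii)] Let $ab$ be a greedy edge, and let $a_1b_1,\dots,a_tb_t$ be shorter greedy edges. Then the polygonal path $(a,a_1,b_1,\dots,a_t,b_t,b)$ has length at least $|ab|+\frac\eps2\sum_j|a_jb_j|$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) Let $ab$ be a greedy edge of length $\ell$, and let $p\in P\cap Z(a,b)$ and $p'\in P\cap Z(b,a)$. When $ab$ is added, all pairs at distance at most $\ell/8$ already have stretch at most $1+\eps$. From then on, the two funnels give
\[
d_N(p,p')\le|pp'|+2\cdot\frac{\eps\ell}8+2\cdot\frac{\eps\ell}8\le(1+\eps)|pp'|.
\]
So $pp'$ does not become a greedy edge later.

Now consider edges as in (i), with span in $[L,2L]$, that start in a stretched ball of radius $L$. All their endpoints lie in a stretched ball of radius $O(L)$. If there were more than a constant number of them, two would have their starting points, and also their end points, within stretched distance $\zeta L/4$. The endpoints of the later edge would then lie in the two zones of the earlier one, a contradiction.

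(ii) Let $\Pi$ be the length of the path and let $S=\sum_j|a_jb_j|$. If one of the remaining $t+1$ segments has length at least $|ab|$, then $\Pi\ge|ab|+S$. Otherwise all of them had been examined before $ab$. At that time,
\[
(1+\eps)|ab|<d_N(a,b)\le S+(1+\eps)(\Pi-S).
\]
Hence $\Pi>|ab|+\frac{\eps}{1+\eps}S$.
\end{proof}

\paragraph{Funnels in the plane.}
Call $r\in P$ \emph{exposed} for $(a,b)$ if, in the own frame of $(a,b)$, no point of $P$ differs from $r$ by a vector with $0<\Delta x\le8\zeta\ell$ and $|\Delta y|\le2\Delta x$.

\begin{lemma}\label{lem:funnel}
Let $d=2$ and let $\zeta$ be a sufficiently small absolute constant. Every pair $(a,b)$ has a funnel of length $O(\ell)$ with $O(1+\rho)$ edges, where $\rho$ is the number of exposed points with $-\zeta\ell\le x<2\zeta\ell$ and $|y|\le7\zeta\ell$.
\end{lemma}
\begin{proof}
Scale so that $\ell=1$; then $m=(\frac12,0)$. It suffices to achieve $|pq|=O(\zeta)$ and excess $O(\zeta\eps)$, with absolute hidden constants. We use~\eqref{eq:ex} with $\sigma^2=\eps$.

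Suppose first that the box $B=[2\zeta,10\zeta]\times[-30\zeta,30\zeta]$ contains a point $q\in P$. For every $p$ in the zone, the path $(p,q,m)$ has excess $O(\zeta\eps)$. So the single segment $qm$ is a funnel.

Now suppose that $B$ contains no point of $P$. Start from a point $p\in P$ in the zone, and move between points of $P$ by steps with $0<\Delta x\le8\zeta$ and $|\Delta y|\le2\Delta x$ for as long as possible. We never reach $x\ge2\zeta$, since the first such point would lie in $B$. So we stop at an exposed point $f(p)$ with $-\zeta\le x<2\zeta$ and $|y|\le7\zeta$. Moreover, $\ex(f(p)-p)\le6\zeta\eps$.

Scan the points $f(p)$ by nonincreasing $x$. Make a point $f$ a \emph{root} unless some earlier root $q$ has $\ex(q-f)\le\zeta\eps$. Every $p$ then has a root $q$ with $\ex(q-p)\le7\zeta\eps$ and $|pq|=O(\zeta)$. By~\eqref{eq:ex}, any two roots satisfy
\begin{equation}\label{eq:roots}
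|\Delta y|>\zeta\sqrt\eps\qquad\text{and}\qquad|\Delta x|<\frac{|\Delta y|^2}{2\zeta}.
\end{equation}

It remains to connect the roots to $m$. Bisect $[-8\zeta,8\zeta)$ repeatedly, so that intervals of level $j$ have length $16\zeta2^{-j}$. We say that a root lies in an interval if its $y$-coordinate does. An interval $I$ is \emph{branching} if both of its halves contain a root. In that case, let $z_I$ be a rightmost root in $I$, translated by $(\zeta2^{-3j/2},0)$, where $j$ is the level of $I$. Join $z_I$ to one point for each half of $I$: to the root in that half if it is unique, and otherwise to $z_{I'}$ for the largest branching interval $I'$ in that half. This gives a binary tree whose leaves are the roots. Join its top vertex to $m$.

By~\eqref{eq:roots}, roots in $I$ differ in $x$ by at most $128\zeta4^{-j}$. So the two edges that lead to $z_I$ have
\[
\tfrac12\zeta2^{-3j/2}\le\Delta x\le129\zeta2^{-3j/2}\qquad\text{and}\qquad|\Delta y|\le16\zeta2^{-j}.
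\]
Each of them has excess at most $256\zeta\eps2^{-j/2}$, and the edge to $m$ has excess $O(\zeta^2\eps)$. Hence every path from a root to $m$ has excess $O(\zeta\eps)$. By~\eqref{eq:roots}, branching intervals have $2^j<16/\sqrt\eps$. The total length is therefore at most
\[
O(1)+\sum_{2^j<16/\sqrt\eps}2^{j+1}\left(129\zeta2^{-3j/2}+16\zeta\sqrt\eps\,2^{-j}\right)=O(1).\qedhere
\]
\end{proof}

\paragraph{Number of edges.}
In the plane we use the funnels of Lemma~\ref{lem:funnel}.

\begin{lemma}\label{lem:size}
For $d=2$, the graph $N$ has $O(n/\sqrt\eps)$ edges.
\end{lemma}
\begin{proof}
Split the circle of directions into $O(1/\sqrt\eps)$ arcs of length at most $\sqrt\eps/2$. Fix an arc, and consider the oriented greedy edges with direction in it. We show that these edges and the funnels at their starting points contribute $O(n)$ edges.

Suppose that $ab$ and $ab'$ are two of them, with $|ab'|\ge2|ab|$ and angle $\phi\le\sqrt\eps/2$. By the law of cosines, $|ab|+|bb'|\le|ab'|+\phi^2|ab|$, contrary to Lemma~\ref{lem:greedy}(ii). So the edges that start at one point have lengths within a factor of $2$. By Lemma~\ref{lem:greedy}(i), there are $O(1)$ of them.

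Next, suppose that a point $r$ is counted in $\rho$ both for $(a,b)$ and for $(a',b')$, with lengths $\ell$ and $\ell'\ge\ell/\zeta$. The vector $b-r$ has length at most $3\ell\le8\zeta\ell'$. It makes an angle of at most $14\zeta\sqrt\eps\le\sqrt\eps/2$ with $b-a$, hence at most $\sqrt\eps$ with $b'-a'$. Then $r$ is not exposed for $(a',b')$, a contradiction. So all edges for which $r$ is counted have length $\Theta(\ell)$, and they start within stretched distance $O(\ell)$ of $r$. By Lemma~\ref{lem:greedy}(i), there are $O(1)$ of them.
\end{proof}

\paragraph{Running time.}
There are $O(n^2)$ shortest-path computations and funnel constructions, each taking polynomial time.

\section{A lower bound for every instance}\label{sec:lower}

In this section we prove the following theorem, for every dimension and every choice of funnels.

\begin{theorem}\label{thm:lower}
The greedy edges have total length $O(\opt_{4\eps}(P))$.
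\end{theorem}

\subsection{Trunks}

Fix a frame $(u,\sigma)$. Let $\gamma$ be a track that starts at $a$ and has span $L$ and axis $h$. We say that $\gamma$ \emph{$\delta$-follows} a monotone track $\tau$ if
\begin{itemize}
\item the $x$-range of $\tau$ contains the interval $[x(a)-12L,\,x(a)+12L]$, and
\item every point $(x,y)$ of $\tau$ with $x$ in this interval has $|y-h(x)|\le\delta L$.
\end{itemize}

\begin{lemma}\label{lem:trunks}
There is a constant $C_1$ such that the following holds whenever $0<\delta\le1$ and $\sigma\le\delta/C_1$. Let $\mathcal E$ be a finite $\mu$-sparse family of tracks contained in a graph $G$. Let $W$ be the total length of the edges of $G$ that make an angle of at most $C_1\sigma/\delta$ with the line $\R u$. Then there is a family of monotone tracks, called \emph{trunks}, such that
\begin{enumerate}
\item[(i)] the trunks have total span $O(W/\delta^2)$;
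\item[(ii)] the tracks in $\mathcal E$ that do not $\delta$-follow any trunk have total span $O(\mu W/\delta^4)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Put $\lambda=24\delta/C_1$ and $\kappa=24/\lambda=C_1/\delta\le1/\sigma$. Distances and balls in this proof are stretched. Scan $\mathcal E$ by nonincreasing span. If an endpoint of the current track $\gamma$, of span $L$, is at distance more than $\lambda L$ from all trunks chosen so far, make $\hat\gamma$ a trunk.

\smallskip\noindent\emph{The trunks are short.}
Let the \emph{tip} of this trunk be its part from that endpoint to the first point at distance $\lambda L/2$ from it. A tip is disjoint from all earlier trunks, so the tips are pairwise disjoint. By Lemma~\ref{lem:track}, the $\kappa$-steep segments of the trunk have stretched length at most $6L/\kappa=\lambda L/4$. So the other segments of the tip have stretched length at least $\lambda L/4$, and hence total $x$-extent at least $\lambda L/(8\kappa)=\lambda^2L/192$. These segments lie in edges of $G$ that make an angle of at most $\kappa\sigma$ with $\R u$. This proves (i).

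\smallskip\noindent\emph{Connecting the trunks.}
For each $\gamma\in\mathcal E$, from $a$ to $b$ with span $L$, fix trunks $\tau_a$ and $\tau_b$ of span at least $L$ that pass within distance $\lambda L$ of $a$ and $b$, respectively. They exist by the selection rule.

Initially each trunk forms its own group and is the \emph{leader} of that group. Go through $\mathcal E$ once more. If $\tau_a$ and $\tau_b$ are in different groups, join them by a segment of stretched length at most $5L$ and merge the groups. A leader of larger span leads the merged group, and the segment is charged to the other leader. That leader has span at least $L$ and is never charged again.

In the end, the trunks and segments of each group form a connected set $\Gamma$. By (i) and Lemma~\ref{lem:track}, these sets have total stretched length $O(W/\delta^2)$.

\smallskip\noindent\emph{Tracks near which $\Gamma$ is not flat.}
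For $\gamma$ as above, let $\Gamma$ be the set of the group of $\tau_a$ and $\tau_b$. In the coordinates $(x,y)$, let $Q$ be a dyadic cube that contains $a$ and has side in $[40L,80L)$. Each cube arises from $O(\mu)$ tracks. If $\Gamma\cap3Q$ is not within distance $\lambda L$ of any line, then $\beta_\Gamma(Q)\ge\lambda/80$. We apply Theorem~\ref{thm:jones} to each $\Gamma$ in the coordinates $(x,y)$. It shows that such tracks have total span $O(\mu\lambda^{-2}\cdot W/\delta^2)=O(\mu W/\delta^4)$.

\smallskip\noindent\emph{The remaining tracks.}
Now $\Gamma\cap3Q$ is within distance $\lambda L$ of a line, which passes within $2\lambda L$ of both $a$ and $b$. Since $\|a-b\|\ge L$, every point of $\Gamma$ in the ball of radius $40L$ around $a$ is within $O(\lambda L)$ of the axis of $\gamma$. For large $C_1$, all these points satisfy $|y-h(x)|\le\delta L$.

The tube defined by $|x-x(a)|\le12L$ and $|y-h(x)|\le\delta L$ lies within distance $28L$ of $a$. The part of $\tau_a$ with $|x-x(a)|\le12L$ is connected and has a point within distance $\lambda L$ of $a$. It therefore stays in the tube. So $\gamma$ $\delta$-follows $\tau_a$, unless an endpoint of $\tau_a$ is within distance $28L$ of $a$.

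Consider an endpoint of a trunk of span $L_\tau$. For each $i\ge0$, it accounts for $O(\mu)$ exceptional tracks with span in $[2^{-i-1}L_\tau,2^{-i}L_\tau]$. Their spans sum to $O(\mu L_\tau)$ over all $i$, and (ii) follows from (i).
\end{proof}

\subsection{Greedy edges along one trunk}

Whether a track follows a trunk depends only on its endpoints, so we apply the term to segments as well.

\begin{lemma}\label{lem:one}
Let $\sigma=3\sqrt\eps$ and $\delta=1/2000$, and let $\tau$ be a monotone track of span $L_\tau$ in the frame $(u,\sigma)$. The oriented greedy edges that make an angle of at most $\sqrt\eps$ with $u$ and $\delta$-follow $\tau$ have total span $O(L_\tau)$.
\end{lemma}
\begin{proof}
Denote the span of such an edge $e$ by $L_e$.

\smallskip\noindent\emph{Dyadic intervals.}
Shift the dyadic grid on the $x$-axis at random. For $e=ab$, with probability at least $\frac12$ the interval $[x(a)-L_e,\,x(b)+L_e]$ lies in a dyadic interval $I_e$ with $6L_e\le|I_e|<12L_e$. Fix a shift for which such edges carry at least half of the total span, and discard the others.

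Edges with the same $I_e$ follow $\tau$ over a common interval. So they start within stretched distance $O(L_e)$ of each other, and by Lemma~\ref{lem:greedy}(i) there are $O(1)$ of them. Losing another constant factor, we may assume that the intervals $I_e$ are distinct and that all ratios of their lengths are powers of $64$.

Choose a dyadic interval $J_e\subseteq[x(a)+L_e/4,\,x(b)-L_e/4]$ of length $|I_e|/64$. It exists because $L_e/11<|I_e|/64<L_e/4$. The \emph{children} of $e$ are the edges $e'$ whose intervals $I_{e'}$ are maximal among those contained in $J_e$. They satisfy $L_{e'}<L_e/32$ and $\sum L_{e'}\le L_e$. Our assumptions give the following nesting property.
\begin{quote}
$(*)$\quad If $e\ne e'$, the intervals $J_e$ and $J_{e'}$ have a common interior point, and $|I_{e'}|\le|I_e|$, then $I_{e'}$ lies in the interval of a child of $e$.
\end{quote}

Call $e$ \emph{covered} if the intervals of its children cover at least half of $J_e$. By $(*)$, the uncovered parts of the intervals $J_e$ have disjoint interiors. Hence the edges that are not covered have total span $O(L_\tau)$.

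\smallskip\noindent\emph{The bending of the trunk.}
Let $\tau(x)$ be the first point of $\tau$ with abscissa $x$. For a dyadic interval $I=[x,x']$ in the range of $\tau$, with halves $I_1$ and $I_2$, put
\[
\ch(I)=|\tau(x)\tau(x')|\qquad\text{and}\qquad g(I)=\ch(I_1)+\ch(I_2)-\ch(I)\ge0 .
\]
Sums of $g$ telescope to differences of lengths of polygonal paths inscribed in $\tau$. Every inscribed path between the endpoints of $\tau$ has length between $L_\tau$ and $(1+\sigma^2)L_\tau$. Therefore
\begin{equation}\label{eq:budget}
\sum_Ig(I)\le\sigma^2L_\tau=9\eps L_\tau .
\end{equation}
Let $D_e$ be the sum of $g(I)$ over the dyadic intervals $I\subseteq J_e$ that properly contain the interval of a child of $e$. By $(*)$, no interval contributes to two of these sums. So $\sum_eD_e\le9\eps L_\tau$, and it remains to show that $D_e\ge\eps L_e/1000$ for every covered edge $e$.

\smallskip\noindent\emph{A covered edge forces bending.}
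Let $e=ab$ be covered, and write $J_e=[x_1,x_2]$. Partition $J_e$ into the intervals of the children and the maximal dyadic intervals that overlap none of them. The chords of $\tau$ over these intervals form a path from $\tau(x_1)$ to $\tau(x_2)$ of length $\ch(J_e)+D_e$.

We modify this path in two ways. For each child $e'=a'b'$ with $I_{e'}=[x,x']$, replace the chord over $I_{e'}$ by $(\tau(x),a',b',\tau(x'))$. Then add the segments $a\,\tau(x_1)$ and $\tau(x_2)\,b$.

Since $e'$ follows $\tau$, Lemma~\ref{lem:four} shows that each replacement adds at most $66\delta^2\sigma^2L_{e'}\le\eps L_{e'}/6000$ to the length. Since $e$ follows $\tau$, the same lemma gives
\[
|a\,\tau(x_1)|+\ch(J_e)+|\tau(x_2)\,b|\le|ab|+\eps L_e/6000 .
\]
So the new path has length at most $|ab|+D_e+\eps L_e/3000$. Skipping its vertices on $\tau$ does not make it longer, and Lemma~\ref{lem:greedy}(ii) applies to the result. Thus
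\[
D_e\ge\frac\eps2\sum_{e'}L_{e'}-\frac{\eps L_e}{3000}.
\]
As $e$ is covered, $\sum_{e'}L_{e'}\ge\frac1{12}\cdot\frac12|J_e|\ge L_e/256$. This gives $D_e\ge\eps L_e/1000$.
\end{proof}

\subsection{Comparison with the optimum}\label{ssec:finish}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Let $G$ be any Steiner $(1+4\eps)$-spanner for $P$. Let $U$ be a maximal set of unit vectors with pairwise angles at least $\sqrt\eps$. Orient the greedy edges arbitrarily, and assign each to a vector $u\in U$ within angle $\sqrt\eps$ of it.

Fix $u$ and use the frame $(u,3\sqrt\eps)$. For an edge $ab$ assigned to $u$, of span $L$, a shortest $ab$-path in $G$ has length at most $(1+4\eps)L/\cos\sqrt\eps\le(1+9\eps)L$. So it is a track. These tracks are $O(1)$-sparse by Lemma~\ref{lem:greedy}(i).

Apply Lemma~\ref{lem:trunks} with $\delta=1/2000$, and then Lemma~\ref{lem:one} to each trunk. The edges assigned to $u$ have total length $O(W_u)$, where $W_u$ is the length of the edges of $G$ within angle $O(\sqrt\eps)$ of $\R u$. Each edge of $G$ is counted for $O(1)$ vectors $u$, so $\sum_uW_u=O(\len(G))$.
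\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main} and Corollary~\ref{cor:stable}]
Run the algorithm with the parameter $\eps'=\min\{\eps/4,\eps_0\}$. By Lemma~\ref{lem:funnel} and Theorem~\ref{thm:lower}, $\len(N)=O(\opt_{4\eps'}(P))$. We claim that this is $O(\opt_\eps(P))$. If $\eps'=\eps/4$, there is nothing to prove. Otherwise $\eps'$ is a constant, so $\opt_{4\eps'}(P)$ is within a constant factor of the MST~\cite{DNS95}, whose length is at most $2\,\opt_\eps(P)$. Since $N$ has stretch at most $1+\eps/4$, this proves the corollary.

By Lemma~\ref{lem:size}, $N$ has $M=O(n/\sqrt\eps)$ edges. Apply Theorem~\ref{thm:mesh} with parameter $\eps'$, and let $V_i$ be the set of endpoints of the edges of $N$ in class $i$. Replace each such edge by a path in $G_i(V_i)$ that is at most $1+\eps'$ times longer. The union of these paths has length at most $(1+\eps')\len(N)$ and stretch at most $(1+\eps')^2\le1+\eps$. Put a vertex at every crossing.

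The graphs $G_i(V_i)$ have $O(M)$ edges in total. Charge each crossing to the shorter of its two edges. By Theorem~\ref{thm:mesh}(b), each edge is charged $O(k^2)=O(1/\eps)$ times. So there are $O(M/\eps)=O(n/\eps^{3/2})$ Steiner points.
\end{proof}

\section{Higher dimensions}\label{sec:high}

For $d\ge3$, the construction of Lemma~\ref{lem:funnel} no longer has length $O(\ell)$. We let different funnels share edges, and we use Steiner points only where $P$ offers no substitute. Let $\Lambda=C_2\log(1/\eps)$ for a large constant $C_2=C_2(d)$.

\paragraph{Cells.}
Let $D$ be a power of $2$, called the \emph{scale}. Put
\[
\eta=\eps D/\Lambda,\qquad\theta_j=2^{-j},\qquad r_j=4^j\eta,\qquad w_j=\theta_jr_j .
\]
The \emph{levels} are the integers $j_0\le j\le J$, where $j_0$ is the least integer with $\theta_{j_0}\le\Lambda^{-2}$ and $J$ is the largest with $r_J\le D/100$. These bounds do not depend on $D$, and $j_0\le J=O(\log\frac1\eps)$ for small $\eps$.

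For each level $j$, fix a maximal set $U_j$ of unit vectors with pairwise angles at least $\theta_j$. For each $v\in U_j$, tile $\R^d$ by boxes of side $r_j/10$ along $v$ and $w_j$ in the orthogonal directions. Such a box, together with $v$, $j$ and $D$, is a \emph{cell}. A cell is \emph{occupied} if its box, tripled about its center, contains a point of $P$. We then fix one such point as its \emph{vertex}. Otherwise the cell is \emph{vacant}, and its vertex is its center. We also tile $\R^d$ by cubes of side $\eta$ and fix a point of $P$ in each cube that has one.

\paragraph{Construction.}
Consider $(a,b)$, with direction $u$ and length $\ell\in[D,2D)$, and a point $p\in P\cap Z(a,b)$. Let $z_*$ be the fixed point in the cube of $p$. For each level $j$, take a vector $v\in U_j$ nearest to $u$, and let $z_j$ be the vertex of the cell for $v$ that contains $p+r_ju$. Let $q$ be the vertex of the last occupied one among these cells, or $z_*$ if all are vacant. Add to the funnel the part of the path $(z_*,z_{j_0},\dots,z_J,m)$ from $q$ onward. We say that $p$ \emph{uses} the vacant cells after $q$. An edge that is already in $N$ is not added again.

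This is a funnel. Indeed, $z_j$ differs from $p+r_ju$ by at most $r_j/4$ along $u$ and by $O(w_j)$ orthogonally to $u$. By~\eqref{eq:ex}, the step to $z_j$ has excess $O(w_j^2/r_j)=O(\eta)$. So does the step from $p$ to $z_*$. The step to $m$ has excess at most $4\zeta^2\eps\ell+O(\eta)$. The total is at most $\eps\ell/8$ if $C_2$ is large. Going straight from $p$ to $q$ does not increase it, and $|pq|\le\ell/8$.

\paragraph{Length analysis.}
Every funnel edge ends at a midpoint or at a used vacant cell. A cell of level $j>j_0$ has $O(1)$ possible predecessors, since their direction is determined up to $O(\theta_j)$ and their position up to a box of size $O(r_j)\times O(w_j)^{d-1}$. A cell of level $j_0$ has $\Lambda^{O(d)}$ possible predecessors, since $r_{j_0}=O(\Lambda^4\eta)$. So the edges that end at a cell of level $j$ have total length at most $\Lambda^{O(d)}r_j$.

Call level $j$ \emph{high} if $r_j>D/\Lambda^3$. Then $w_j\ge\sqrt\eps D/\Lambda^2$ and $\theta_j\le\sqrt\eps\Lambda$, so one funnel involves only $\Lambda^{O(d)}$ cells of high levels. The edges that end at these cells or at the midpoint therefore have length at most $\Lambda^{O(d)}\ell$ per funnel. By Theorem~\ref{thm:lower}, their total is at most $\Lambda^{O(d)}\opt_{4\eps}(P)$.

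The next lemma handles the other levels. Summing it over the $O(\Lambda)$ levels gives $\len(N)\le\Lambda^{O(d)}\opt_{4\eps}(P)$. Choosing the parameter as in Section~\ref{ssec:finish} then proves Theorem~\ref{thm:high}.

\begin{lemma}\label{lem:vacant}
Let $j$ be a level that is not high. The sum of $r_j$ over the used vacant cells of level $j$, of all scales, is at most $\Lambda^{O(d)}\opt_{4\eps}(P)$.
\end{lemma}
\begin{proof}
Write $\theta=\theta_j$, so that $\sqrt\eps\Lambda\le\theta\le\Lambda^{-2}$. Let $G$ be a Steiner $(1+4\eps)$-spanner. For each used vacant cell, choose one point $p$ that uses it, in the funnel of some $(a,b)$ with direction $u$. Write $r=r_j$ and $w=w_j$ for the scale $D$ of this cell.

Follow a shortest path in $G$ from $p$ to $b$ until its projection onto $pb$ first reaches length $\Lambda^2r$. This part has length at most
\[
\Lambda^2r+4\eps|pb|\le(1+12\theta^2/\Lambda)\,\Lambda^2r ,
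\]
because $\eps D=\Lambda\theta^2r$. So its chord makes an angle $O(\theta/\sqrt\Lambda)$ with $pb$, and hence also with $u$. Fix a maximal set of unit vectors with pairwise angles at least $\theta/\sqrt\Lambda$, and assign the cell to a member $u^*$ nearest to $u$. Let $\sigma=C_3\theta/\sqrt\Lambda$ for a large constant $C_3$. Then the part above is a track in the frame $(u^*,\sigma)$, with span $L\in[\Lambda^2r/2,\,2\Lambda^2r]$.

Fix $u^*$. Tracks of comparable span come from $O(1)$ scales, and their cells have $O(1)$ possible directions. If they start in one stretched ball of radius $L$, their boxes meet a region of size $O(\Lambda^2r)\times O(\Lambda^2w)^{d-1}$. So the tracks are $\mu$-sparse with $\mu=\Lambda^{O(d)}$. Apply Lemma~\ref{lem:trunks} with $\delta=\Lambda^{-2}$, which is allowed since $\sigma\le C_3\Lambda^{-5/2}$. Each edge of $G$ is counted in $W$ for $\Lambda^{O(d)}$ vectors $u^*$. Hence it suffices to show that the tracks that $\delta$-follow one trunk $\tau$, of span $L_\tau$, satisfy $\sum r=O(\mu L_\tau)$.

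Consider two such tracks, starting at $p$ and $p'$, with parameters $r'\le r$. We claim that
\begin{equation}\label{eq:hole}
x(p')-x(p)\notin[0.95r,\,1.05r].
\end{equation}
Suppose not. The $y$-coordinate of $\tau$ at abscissa $x(p')$ is within $2r$ of $y(p')$, and within $2r$ of the axis of the first track. So $|y(p')-y(p)|\le7r$. It follows that
\[
p'-(p+ru)=tu^*+z,\qquad\text{where } |t|\le0.05r\text{ and }|z|\le8\sigma r=O(w/\sqrt\Lambda).
\]
The direction $v$ of the first cell is within angle $2\theta$ of $u^*$. So this vector has a component of at most $r/10$ along $v$, and at most $w$ orthogonally to $v$. Thus $p'\in P$ lies in the tripled box of the cell. But the cell is vacant, and~\eqref{eq:hole} follows.

Give each track the interval $[x(p)+r,\,x(p)+1.05r]$, which lies in the range of $\tau$. By~\eqref{eq:hole}, two of these intervals are disjoint if $r'\le r/32$. So the intervals that contain a given abscissa come from $O(1)$ scales. Their tracks start within stretched distance $O(L)$ of one point of $\tau$, so there are $O(\mu)$ of them. Hence $\sum0.05r=O(\mu L_\tau)$.
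\end{proof}

\section{Points in a square}\label{sec:square}

\begin{proof}[Proof of Theorem~\ref{thm:square}]
For the upper bound, consider the greedy edges with length in $[\ell,2\ell)$. By the proof of Lemma~\ref{lem:size}, there are $O(n/\sqrt\eps)$ of them. In each of $O(1/\sqrt\eps)$ frames, the unit square is covered by $O(1/(\sqrt\eps\,\ell^2))$ stretched balls of radius $\ell$. So by Lemma~\ref{lem:greedy}(i), their number is also $O(1/(\eps\ell^2))$. Summing over powers of two and using Lemma~\ref{lem:funnel},
\[
\len(N)=O\Big(\sum_\ell\min\Big\{\frac{n\ell}{\sqrt\eps},\frac1{\eps\ell}\Big\}\Big)=O(\eps^{-3/4}\sqrt n).
\]

For the lower bound, let $\ell=\eps^{-1/4}n^{-1/2}$, which is at most a small constant, and let $\sigma=2\sqrt\eps$. Choose $\Omega(1/\sqrt\eps)$ unit vectors $u$ whose lines make pairwise angles greater than $4\sigma$. In each frame $(u,\sigma)$, pack $\Omega(n)$ disjoint stretched balls of radius $30\ell$ into the square. At the center of each ball, place a rectangle of Euclidean size $\ell\times\sqrt\eps\,\ell$, with its long side along $u$, and its translate by $2\ell u$. Each rectangle has area $1/n$, so with constant probability both contain a point of $P$.

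When they do, every Steiner $(1+\eps)$-spanner contains a track between these points, of span $L\in[\ell,3\ell]$. By Lemma~\ref{lem:track}, its monotone version stays in the ball, and its $2$-steep segments have total $x$-extent at most $3L/4$. So within the ball, the spanner has length at least $\ell/4$ in edges within angle $2\sigma$ of $\R u$. These contributions are disjoint for different balls and different $u$. Their expected sum is $\Omega(n\ell/\sqrt\eps)=\Omega(\eps^{-3/4}\sqrt n)$.
\end{proof}

\section{Conclusion and Future Directions}

In the plane, a greedy algorithm with funnels gives a noncrossing Steiner spanner whose length is optimal up to a constant for each input, and whose size is nearly optimal in the worst case.

We did not obtain a constant ratio for $d\ge3$. Theorem~\ref{thm:lower} holds with a constant in every dimension, so the whole loss in Theorem~\ref{thm:high} comes from the funnels. Removing it seems to require dividing the permitted excess among the levels of a funnel in a way that depends on the instance.

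Our bound on the number of Steiner points is not instance-optimal. Can the minimum size of a noncrossing Steiner $(1+\eps)$-spanner for a given point set be approximated within a factor subpolynomial in $1/\eps$?

Finally, our argument uses the stretch guarantee for all shorter pairs. It would be interesting to know whether a constant ratio is possible when only prescribed pairs have length bounds, as in shallow-light trees.

\end{document}
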